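\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{Genus one fibered Calabi--Yau threefolds of large index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cla}[thm]{Claim}
\newtheorem*{mthm}{Main Theorem}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}
\maketitle

\begin{abstract}\noindent
The \emph{index} of a genus one fibration is the least degree of a multisection. The largest index in the literature for a Calabi--Yau threefold is $6$. We show that every positive integer up to $39$, and also $41$, is the index of a flat genus one fibration over $\PP^1\times\PP^1$ on a simply connected Calabi--Yau threefold of Picard number $3$.
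\end{abstract}

\section{Introduction}

A \emph{Calabi--Yau threefold} is a smooth, projective and simply connected threefold with trivial canonical bundle. A \emph{genus one fibration} on it is a morphism $\pi:X\to B$ onto a normal surface whose general fiber is a smooth connected curve of genus one. The degrees of divisors on a general fiber form a subgroup of $\Z$, and its positive generator $\lambda_{X/B}$ is called the \emph{index} of $\pi$. The index of an elliptic K3 surface can be any positive integer. For Calabi--Yau threefolds it has been asked which indices occur. The question is also of interest in F-theory, where a fibration of index $N$ gives rise to the discrete gauge group $\Z/N$ (\cite{BM}, \cite{KSS}). The largest value found so far is $6$ (\cite{AGO}, see also \cite{Li}). We prove that much larger values occur, already over $\PP^1\times\PP^1$ and with the least possible Picard number.

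\begin{mthm}
Let $N$ be an integer with $1\le N\le 39$ or $N=41$.
\begin{enumerate}
\item There is a Calabi--Yau threefold $X$ with a flat genus one fibration $\pi:X\to\PP^1\times\PP^1$ of index $N$.
\item We can choose $X$ so that its Picard number is $3$ and $\pi^*C$ is a prime divisor for every irreducible curve $C\subset\PP^1\times\PP^1$.
\end{enumerate}
\end{mthm}

\noindent
Thus the large index does not come from singularities of the base, nor from multiple or reducible fibers along curves.

Let us compare this with earlier work. Examples of index at most $5$ are obtained by writing the fibers as double covers, plane cubics, intersections of two quadrics or Pfaffian quintics (\cite{BM}, \cite{KSS}). The examples of index $6$ in \cite{AGO} are free quotients. They are not simply connected, and their bases are singular. In the other direction, we have the following.

\begin{thm}[\cite{Gr}]\label{gross}
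Up to birational equivalence, Calabi--Yau threefolds with a genus one fibration over a rational surface form finitely many families.
\end{thm}

\noindent
So one cannot hope for an infinite list in Main Theorem. We do not determine the largest possible index, and we leave open the value $40$ and the case of the base $\PP^2$.

We never write equations for the fibers. We glue two threefolds, each fibered in rational elliptic surfaces, along an elliptic K3 surface, and smooth the union by the method of Kawamata and Namikawa \cite{KN}. Degenerations of this shape, and the numerical condition $12+12=24$ which governs them, are familiar from heterotic/F-theory duality (\cite{FMW}, \cite{AM}). In that language our two pieces correspond to line bundle backgrounds, as in \cite{HT}. Twisting the gluing by an automorphism of the K3 surface was used by Hashimoto and Sano \cite{HS} to produce non-K\"ahler manifolds, and the effect of non-primitive lattices on such gluings appears in \cite{CHNP}. Here each piece has a section, but the two sections differ on the K3 surface. The index is the order of this difference modulo the classes which extend to the pieces. We make that order large by an explicit computation in the lattice $E_8$.

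\paragraph{Notation and conventions.}
We work over $\C$. We write $\Lambda$ for the positive definite lattice $E_8$ and $U$ for the hyperbolic plane. A \emph{root} of a positive definite lattice is a vector $r$ with $|r|^2=2$. For a homomorphism $\varphi$ of such lattices, $\varphi^*$ is its adjoint and $\|\varphi\|^2=\operatorname{tr}(\varphi^*\varphi)$.

\section{The proof of Main Theorem}

We first describe the input of the construction. A \emph{datum of order $N$} consists of
\begin{itemize}
\item a sublattice $W\subset\Lambda\oplus\Lambda$ without roots, such that $(\Lambda\oplus\Lambda)/W$ is finite cyclic;
\item homomorphisms $\varphi_1,\varphi_2:\Lambda\to W$ with $\|\varphi_1\|^2=\|\varphi_2\|^2=24$, such that the map $\varphi:\Lambda\oplus\Lambda\to W$, $(y_1,y_2)\mapsto\varphi_1y_1+\varphi_2y_2$, is injective;
\item an element $a\in W$ whose class in $W/\operatorname{Im}\varphi$ has order $N$.
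\end{itemize}
The two smoothing theorems that we use are stated at the end of this section.

\begin{proof}[Proof of Main Theorem]
We reduce the theorem to lattice theory by the following claim.

\begin{cla}\label{claim}
If there is a datum of order $N$, then there is a fibration with the properties {\rm (i)} and {\rm (ii)}.
\end{cla}

\noindent
Assuming Claim \ref{claim} for the moment, we construct the data. Realize $\Lambda$ in $\Q^8$, with standard basis $\varepsilon_1,\dots,\varepsilon_8$, as the set of vectors in $\Z^8$ with even coordinate sum together with the vectors in $(\frac12+\Z)^8$ with odd coordinate sum. Put
\[
A=\frac12\begin{pmatrix}
0&-1&0&1&1&-2&1&0\\
1&0&1&0&0&-1&2&-1\\
0&-1&0&-1&1&0&1&0\\
-1&0&1&0&2&1&0&-1\\
-1&0&-1&-2&0&-1&0&-1\\
2&1&0&-1&1&0&1&0\\
-1&-2&-1&0&0&-1&0&-1\\
0&1&0&1&1&0&1&0
\end{pmatrix},\qquad \theta=1+A,
\]
\[
w=(2,3,5,7,8,10,12,15),\qquad \xi=\varepsilon_5+\varepsilon_7,\qquad r_j=(\tfrac12,\dots,\tfrac12)-\varepsilon_j .
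\]
The vectors $\xi$ and $r_j$ are roots. The matrix $A$ is skew-symmetric. It preserves $\Lambda$, as one checks on the generators $\varepsilon_j-\varepsilon_{j+1}$, $2\varepsilon_1$ and $r_1$. Direct computation gives
\begin{equation}\label{basic}
\|\theta\|^2=22,\qquad \theta^*w=31\xi,\qquad \theta\xi=(1,\dots,1),
\end{equation}
\begin{equation}\label{short}
\begin{aligned}
Ar_1&=(0,0,0,1,-1,0,-1,1),\\
Ar_2&=\tfrac12(1,1,1,1,-3,1,-1,1),\\
Ar_3&=(0,0,0,0,-1,1,-1,1).
\end{aligned}
\end{equation}

For every root $r$ we have $1\le|w\cdot r|\le29$. This is clear for $r=\pm\varepsilon_i\pm\varepsilon_j$. For the other roots, $w\cdot r$ equals $31$ minus the sum of an odd number of coordinates of $w$. The coordinates add up to $62$, and no three of them add up to $31$, which gives the assertion.

Since $A$ is skew-symmetric, $\theta$ is injective. By \eqref{basic}, $\theta\Lambda$ is contained in $\{y\in\Lambda\mid w\cdot y\equiv0 \bmod 31\}$, which has index $31$ and contains no root. The inequality of arithmetic and geometric means gives $|\det\theta|\le(22/8)^4<62$. Hence $\theta\Lambda$ is equal to this sublattice.

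Let $P$ be the set of integers $p$ for which there are roots $\eta,x\in\Lambda$ with
\begin{equation}\label{pair}
\theta\eta\cdot x=3,\qquad \eta\cdot\theta^{-1}x=p/31 .
\end{equation}
By \eqref{basic}, the pair $(\xi,r_j)$ satisfies \eqref{pair} with $p=w\cdot r_j=31-w_j$. For $j=1,2,3$ we have $|\theta^*r_j|^2=6$ by \eqref{short}. So $\xi_j'=\theta^*r_j-\xi$ is a root, and
\[
\theta\xi_j'\cdot r_j=6-3=3,\qquad \xi_j'\cdot\theta^{-1}r_j=2-(31-w_j)/31=(31+w_j)/31 .
\]
Therefore
\[
P\supset\{23,\,24,\,26,\,28,\,29,\,33,\,34,\,36\}.
\]

Take $p_1,p_2$ in this list, with corresponding pairs $(\eta_1,x_1)$ and $(\eta_2,x_2)$. Put
\[
x=(x_1,x_2),\qquad W=(\theta\Lambda\oplus\theta\Lambda)+\Z x,
\]
\[
\varphi_1y=(\theta y,0)-(\eta_1\cdot y)\,x,\qquad \varphi_2y=(0,\theta y)-(\eta_2\cdot y)\,x .
\]
Each $x_i$ generates $\Lambda/\theta\Lambda\cong\Z/31$. So $W$ has index $31$ in $\Lambda\oplus\Lambda$, and it meets each summand in $\theta\Lambda$. A root of $\Lambda\oplus\Lambda$ lies in one of the summands, hence $W$ has no roots. Moreover
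\[
\|\varphi_i\|^2=\|\theta\|^2-2\,\theta\eta_i\cdot x_i+|\eta_i|^2|x|^2=22-6+8=24 .
\]
The map $\varphi$ is a rank one perturbation of $\theta\oplus\theta$, so
\[
\det\varphi=31^2\Bigl(1-\frac{p_1+p_2}{31}\Bigr)=-31\,(p_1+p_2-31).
\]
Thus $\varphi$ is injective, and its image has index $n=p_1+p_2-31$ in $W$. The quotient $W/\operatorname{Im}\varphi$ is generated by $x$. So for every divisor $N$ of $n$, the element $a=(n/N)x$ completes a datum of order $N$.

The sum $p_1+p_2$ takes the following values:
\[
\begin{array}{llll}
51=23+28,&52=23+29,&53=24+29,&54=26+28,\\
55=26+29,&56=28+28,&57=28+29,&58=29+29,\\
59=26+33,&60=26+34,&61=28+33,&62=28+34,\\
63=29+34,&64=28+36,&65=29+36,&66=33+33,\\
67=33+34,&68=34+34,&69=33+36,&70=34+36,\\
72=36+36.
\end{array}
\]
Hence $n$ can be $41$ or any integer from $20$ to $39$. Every positive integer less than $20$ divides one of these, so Main Theorem follows from Claim \ref{claim}.

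It remains to prove Claim \ref{claim}. We fix a datum of order $N$.

\paragraph{Step 1.}
We construct the K3 surface and two markings of it. Write $W=\{y\mid \ell(y)\equiv0\bmod m\}$ for a linear form $\ell:\Lambda\oplus\Lambda\to\Z$, and let $u\in U$ be a primitive isotropic vector. Then $y\mapsto y+(\ell(y)/m)u$ is a primitive embedding of $W(-1)$ into $\Lambda(-1)^{\oplus2}\oplus U$. So $U\oplus W(-1)$ embeds primitively into the K3 lattice. By the surjectivity of the period map, it is the Picard lattice of a projective K3 surface $S$. This surface has an elliptic fibration $S\to\Gamma=\PP^1$ with a section $O$ and fiber class $f$, such that $f^\perp/\Z f\cong W(-1)$ (Chapters 11 and 14, \cite{Huy}).

As $W$ has no roots, all fibers are reduced and irreducible. Therefore each class of fiber degree $1$ in $\Pic S/\Z f$ is represented by a unique section. If two sections $P,Q$ differ by $y\in W$, then $(P-Q)^2=-|y|^2$, that is,
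\begin{equation}\label{sections}
P\cdot Q=\tfrac12|y|^2-2 .
\end{equation}

Let $I$ be the lattice with orthogonal basis $h,e_1,\dots,e_9$, where $h^2=1$ and $e_j^2=-1$. Put $\delta=3h-\sum e_j$. Then $I=\Z e_9\oplus\Z\delta\oplus\Lambda(-1)$, where the last summand is the orthogonal complement of the first two. Define $\psi_1,\psi_2:I\to\Pic S/\Z f$ by
\[
\psi_i(\delta)=0,\qquad \psi_i|_{\Lambda(-1)}=\varphi_i,\qquad \psi_1(e_9)=O,\qquad \psi_2(e_9)=O+a .
\]
Note that $\psi_i(z)\cdot f=z\cdot\delta$. Write $z_i=d_ie_9+c_i\delta+y_i$. The equation $\psi_1(z_1)=\psi_2(z_2)$ means that $d_1=d_2$ and $d_1a=\varphi_1y_1-\varphi_2y_2$. By the definition of a datum, its solutions form a free group with a basis
\begin{equation}\label{kernel}
(\delta,0),\quad(0,\delta),\quad(M_1,M_2),\qquad\text{where } M_1\cdot\delta=M_2\cdot\delta=N .
\end{equation}

The vectors $h-e_1-e_2-e_3$ and $e_j-e_{j+1}$ are the simple roots of an affine root system of type $E_8$, with null root $\delta$. Since $M_i\cdot\delta>0$, an element of the affine Weyl group moves $M_i$ into the fundamental chamber. We compose $\psi_i$ with its inverse, and so we may assume that
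\begin{equation}\label{dominant}
M_i\cdot\alpha\ge0\quad\text{for all positive roots }\alpha .
\end{equation}
This change preserves \eqref{kernel} and the formula $\psi_i(z)\cdot f=z\cdot\delta$. It alters the induced map $\delta^\perp/\Z\delta\to W$ only by an isometry of the source.

\paragraph{Step 2.}
We construct a threefold $Y_i$ from $\psi_i$. In this step and the next we drop the index $i$. Let $P_j$ be the section representing $\psi(e_j)$, and let $H$ be a line bundle representing $\psi(h)$. It has degree $3$ on the fibers, so it embeds $S$ as a relative cubic in a $\PP^2$-bundle over $\Gamma$. The direct image of $H$ on $\Gamma$ has degree $\chi(H)-3=\frac12H^2-1$. Hence the anticanonical class of the $\PP^2$-bundle is $3H+(3-\frac12H^2)F$, where $F$ denotes the class of a fiber over $\Gamma$.

Blow up $P_1,\dots,P_9$ successively. Each center is taken inside the strict transform of $S$, which remains isomorphic to $S$. We obtain a smooth projective rational threefold $Y\supset S$, smooth over $\Gamma$. The fiber $Y_\gamma$ over $\gamma\in\Gamma$ is a plane blown up nine times at smooth points of the irreducible cubic $S_\gamma$. We have $\Pic Y/\Z F=I$, and restriction to $S$ induces $\psi$. The class $K_Y+S$ is a multiple of $F$, and it restricts to $K_S=0$. Thus $S\sim-K_Y$.

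We show that the normal bundle of $S$ is trivial. The classes $e_j-e_k$ form a root system $A_8$ of full rank in $\delta^\perp/\Z\delta$. For this root system the sum of $r\otimes r$ over the positive roots is $9$ times the identity. Hence $\sum_{j<k}|\psi(e_j-e_k)|^2=9\cdot24=216$, and \eqref{sections} gives
\[
\Bigl(\sum P_j\Bigr)^2=-18+2\,(108-72)=54 .
\]
Since $\psi(\delta)=0$, we have $3H\sim\sum P_j+cf$ for some integer $c$. Squaring gives $H^2=6+2c$. It follows that
\[
S|_S\sim 3H+(3-\tfrac12H^2)f-\sum P_j\sim(c+3-3-c)f=0 .
\]
As $H^1(\OO_Y)=0$, the system $|S|$ is a pencil without base points. Together with the map to $\Gamma$ it defines
\[
\pi_Y:Y\to\Gamma\times\PP^1 .
\]
On each $Y_\gamma$ this is the anticanonical elliptic fibration, and $S_\gamma$ is one of its fibers. In particular all fibers of $\pi_Y$ are curves.

\paragraph{Step 3.}
We show that $M$ is $\pi_Y$-nef, and that it has degree $0$ on only finitely many curves in the fibers of $\pi_Y$, all disjoint from $S$. An irreducible fiber has class $\delta$, so $M$ has degree $N$ on it. A component $C\subset Y_\gamma$ of a reducible fiber is a $(-2)$-curve disjoint from $S$. Its class $\alpha$ is a root in $\delta^\perp$. Either $\alpha\cdot h>0$, or $\alpha=e_j-e_k$ with $j<k$. So $\alpha$ is a positive root, and $M\cdot C\ge0$ by \eqref{dominant}.

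The class $\psi(\alpha)\in W$ is nonzero, so it is represented by $P-O$ for a section $P\ne O$. Its restriction to $S_\gamma$ is trivial, because $C$ does not meet $S$. Thus $P$ meets $O$ over $\gamma$. There are only $240$ roots modulo $\delta$, so there are only finitely many such $\gamma$, and finitely many $C$.

The canonical class of $Y$ is $\pi_Y$-trivial. By the relative base point free theorem (Theorem 3.24, \cite{KM}), there is a contraction $Y\to\overline Y$ of exactly the curves $C$ with $M\cdot C=0$, and $M$ descends to a line bundle on $\overline Y$ which is ample over $\Gamma\times\PP^1$. This contraction is crepant, so $\overline Y$ has rational singularities. It is an isomorphism near $S$.

\paragraph{Step 4.}
We smooth the union $X_0=Y_1\cup_SY_2$. Its dualizing sheaf is trivial, and $H^1(\OO_{X_0})=H^2(\OO_{X_0})=0$. A line bundle on $X_0$ is a pair of line bundles on $Y_1$ and $Y_2$ with the same restriction to $S$. By \eqref{kernel}, $\Pic X_0$ has a basis
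\[
F=(F,F),\qquad T_1=(S,0),\qquad T_2=(0,S),\qquad M=(M_1,M_2),
\]
where we lift the classes $M_i$ so that their restrictions to $S$ agree.

Theorem \ref{KN} gives a smoothing $\XX\to\Delta$ over a disc, which we shrink freely. Let $Z$ be a smooth fiber. Line bundles on $X_0$ extend uniquely to $\XX$, and we use the same letters for the extensions. We have $K_Z\sim0$ and $H^1(\OO_Z)=H^2(\OO_Z)=0$. Since $\OO_\XX(Y_1)$ restricts to $T_2-T_1$ on $X_0$, the bundles $T_1$ and $T_2$ have the same restriction $T$ to $Z$.

From the sequence $0\to L\to L|_{Y_1}\oplus L|_{Y_2}\to L|_S\to0$, we see that each of $L=F,T_1,T_2$ is globally generated on $X_0$, with $h^0=2$ and $h^1=0$. So the three pencils extend to $\XX$. The fibers of the resulting map to $\Gamma\times\PP^1\times\PP^1\times\Delta$ have dimension at most $1$, since this holds on $X_0$. On $Z$ the last two pencils coincide. We obtain
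\[
\pi_Z:Z\to\Gamma\times\PP^1
\]
with fibers of dimension at most $1$. A general fiber is a small deformation of a general fiber of $\pi_{Y_1}$, so it is a smooth connected curve of genus one. Its class is $F\cdot T$, and $F\cdot T\cdot M=N$.

Topologically $Z=V_1\cup V_2$, where $V_i$ is the complement of a tubular neighborhood of $S$ in $Y_i$, and $V_1\cap V_2$ is the product of $S$ with a circle. The exceptional curve $e_9$ in a fiber of $Y_i\to\Gamma$ meets $S$ transversally in one point, so a meridian of $S$ is contractible in $V_i$. Hence $V_1$, $V_2$ and $Z$ are simply connected. The Gysin sequence gives $H^2(V_i,\Z)=\Pic Y_i/\Z S$, and the Mayer--Vietoris sequence reads
\[
\Z\longrightarrow H^2(Z,\Z)\longrightarrow \Pic Y_1/\Z S\oplus\Pic Y_2/\Z S\longrightarrow H^2(S,\Z).
\]
The image of the first map contains the nonzero class $T$. So every class in $\Pic Z=H^2(Z,\Z)$ is the sum of a class coming from $\Pic X_0$ and a rational multiple of $T$. We conclude that $F,T,M$ form a basis of $\Pic Z\otimes\Q$, and that the degrees of line bundles on a general fiber of $\pi_Z$ form the group $N\Z$.

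\paragraph{Step 5.}
The manifold $Z$ need not be projective, and we now correct this. Put $L_b=M+b(F+T_1+T_2)$. By Step 3, for $b\gg0$ both $L_{b-1}$ and $L_b$ are pulled back from ample line bundles on $\overline Y_1\cup_S\overline Y_2$. The singularities of the $\overline Y_i$ are rational, so all large powers of these two bundles are globally generated on $X_0$ and have vanishing $H^1$. We may therefore assume that $L_{b-1}^k$, $L_b^k$ and $L_b^{k+1}$ are globally generated on $\XX$ for some $k>0$.

Then $L_b$ defines a contraction $Z\to\overline Z$ onto a normal projective threefold, and descends to an ample line bundle on it. The exceptional locus has dimension at most $1$, because this is so on $X_0$. On $Z$ we have $L_b=L_{b-1}+F+2T$, and the three summands are nef. Hence $F$, $T$ and $M$ have degree $0$ on every contracted curve. It follows that $\pi_Z$ factors through $\overline Z$, and that $F$, $T$ and $M$ descend to line bundles on $\overline Z$. These classes span $\Pic Z\otimes\Q$ and the contraction is small, so $\overline Z$ is $\Q$-factorial. It has terminal Gorenstein singularities, trivial canonical class and $H^1(\OO_{\overline Z})=H^2(\OO_{\overline Z})=0$. It is also simply connected, because $Z$ is.

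By Theorem \ref{NS}, $\overline Z$ has a smooth small deformation $X$. Line bundles on $\overline Z$ extend uniquely, so $X$ is projective and $K_X\sim0$. The singularities of $\overline Z$ are isolated hypersurface singularities, whose Milnor fibers are $2$-connected. Up to homotopy, $\overline Z$ is obtained from $X$ by collapsing these Milnor fibers. Therefore $X$ is simply connected, and
\[
\Pic X=H^2(X,\Z)=H^2(\overline Z,\Z)=\Pic\overline Z ,
\]
compatibly with intersection numbers. The last group is a subgroup of $\Pic Z$ containing $F$, $T$ and $M$. In particular $X$ is a Calabi--Yau threefold of Picard number $3$.

We have $H^1(\overline Z,F)=H^1(Z,F)=0$, and likewise for $T$. So both pencils extend to $X$ and define $\pi:X\to\PP^1\times\PP^1$. As in Step 4, its fibers have dimension at most $1$, and a general fiber is a smooth connected curve of genus one. Since $X$ and the base are smooth, $\pi$ is flat. Its index is $N$, by Step 4 and the description of $\Pic X$. This proves (i).

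Finally, let $C\subset\PP^1\times\PP^1$ be an irreducible curve. A component $D$ of $\pi^{-1}(C)$ dominates $C$ and has degree $0$ on a general fiber of $\pi$. So its class is a rational combination of $F$ and $T$, and it has degree $0$ on every curve in a fiber. The fibers are connected, hence $D$ is the only component. The preimage of a general line in a ruling with positive degree on $C$ is a smooth elliptic surface with trivial canonical bundle. By Kodaira's canonical bundle formula it has no multiple fibers, so $D$ has multiplicity one in $\pi^*C$. This proves (ii), and completes the proofs of Claim \ref{claim} and Main Theorem.
\end{proof}

\begin{thm}[Theorem 4.2, \cite{KN}; for the proper case see Section 2, \cite{HS}]\label{KN}
Let $X_0=Y_1\cup_SY_2$ be a simple normal crossing union of two smooth projective threefolds. Assume that $\omega_{X_0}\cong\OO_{X_0}$, that $H^2(\OO_{X_0})=H^1(\OO_{Y_1})=H^1(\OO_{Y_2})=0$, and that $N_{S/Y_1}\otimes N_{S/Y_2}\cong\OO_S$. Then $X_0$ is the central fiber of a proper flat map from a complex manifold to a disc, whose other fibers are smooth.
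\end{thm}

\begin{thm}[\cite{NS}]\label{NS}
Let $V$ be a $\Q$-factorial projective threefold with terminal singularities, $K_V\sim0$ and $H^1(\OO_V)=0$. Then $V$ has a flat deformation whose general fiber is smooth.
\end{thm}

\end{document}
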